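\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\em #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.} }
\newcommand{\B}{{\cal B}}
\newcommand{\Q}{{\cal Q}}
\newcommand{\LL}{{\cal L}}
\newcommand{\PP}{{\cal P}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf The Expanding Direction of Renormalization\\[3pt] for Real Critical Exponents}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
\smallskip
We consider unimodal maps $F(|x|^r)$ with any real exponent $r\ge 30$. We prove that the renormalization operator has exactly one periodic point for each periodic combinatorics. This point is hyperbolic and has exactly one expanding direction. The same holds on the whole horseshoe of bounded type. No concavity is assumed. The main tool is a norm on quadratic differentials which is contracted by $x\mapsto |x|^r$, although this map is not the restriction of a branched covering of the sphere unless $r$ is even.

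\bigskip
\centerline{\bf Contents}
\smallskip
\noindent \S 1 Introduction.\\
\S 2 The Renormalization Operator and the Induced Operator.\\
\hspace*{10pt} \S 2.1 The linearization. \quad \S 2.2 Known bounds. \quad \S 2.3 Dual solutions.\\
\S 3 A Norm Contracted by the Power Map.\\
\hspace*{10pt} \S 3.1 The norm. \quad \S 3.2 The contraction.\\
\S 4 The Construction of the Expanding Direction.\\
\hspace*{10pt} \S 4.1 Bounded dual solutions vanish. \quad \S 4.2 Uniqueness and hyperbolicity.\\
\hspace*{10pt} \S 4.3 Counting the expanding directions.

\section*{\S 1 Introduction}

\head{The renormalization operator}
Let $r>1$. A {\em map of exponent $r$} is a map $f(x)=F(|x|^r)$ of $[-1,1]$ into itself, where $F$ is $C^3$ on $[0,1]$, $F(0)=1$ and $F'<0$. It is {\em renormalizable} with period $p\ge2$ if, for $\lambda=f^p(0)\neq0$ and $J=[-|\lambda|,|\lambda|]$, the intervals $J,f(J),\dots,f^{p-1}(J)$ are disjoint and $f^p(J)\subset J$. Taking the least such $p$, put
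\[ Rf(x)=\lambda^{-1}f^p(\lambda x). \]
The order of these intervals on the line is the {\em type} of $f$. Throughout, all periods are bounded by an arbitrary fixed number $p_*$.

A {\em tower} is a sequence $(f_n)_{n\in\mathbb Z}$ of maps of exponent $r$ such that $Rf_n=f_{n+1}$ and the functions $\log|F_n'|$ are bounded in $C^2$. Every periodic point of $R$ gives a tower.

\head{Universality for real exponents}
The explanation of universality proposed by Feigenbaum and by Coullet and Tresser takes the following form for bounded combinatorics.

\stmt{Conjecture A}{For every $r>1$, each two-sided sequence of types belongs to exactly one tower. Along the towers $R$ is hyperbolic, with one expanding direction.}

For period doubling and $r=2$, Lanford [La] obtained a hyperbolic fixed point with the help of a computer. Jiang, Morita and Sullivan [JMS] constructed an expanding direction at this point from a transfer operator, assuming that the fixed point is concave. They asked for a proof without this assumption, both to treat the other periodic points and because concavity fails for large $r$. Eckmann and Epstein [EE] found an expanding eigenvalue for period doubling with a general exponent. Neither argument controls the rest of the spectrum.

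For even integers $r$ the conjecture follows from the work of Sullivan [S], McMullen [Mc] and Lyubich [Ly]; see also [FMP] and [AL]. Much less is known for other exponents. Martens [Ma] proved that periodic points exist for all $r>1$. Period doubling was studied for $r$ near $1$ in [CEL], and the limit $r\to\infty$ in [EW] and [LS]. The closest results to ours are those of Cruz and Smania [CS] for periodic combinatorics and of Gorbovickis and Yampolsky [GY] for bounded combinatorics. They prove the conjecture when $r$ is sufficiently close to an even integer, the required distance depending on the integer and on the combinatorial bound.

\head{What is proved in this paper}
We prove Conjecture A on a half-line of exponents which does not depend on $p_*$.

\stmt{Main Theorem}{Let $r\ge30$ be real and let $p_*\ge2$.

(1) Each two-sided sequence of types belongs to exactly one tower.

(2) The derivative of $R$ on analytic variations of $F$ is uniformly hyperbolic along the towers. The expanding space has dimension one and the contracting space has codimension one. In particular, each sequence of types of period $k$ belongs to exactly one map $g$ with $R^kg=g$. The operator $DR^k(g)$ has a simple real eigenvalue $\delta$ with $|\delta|>1$, and all its other eigenvalues lie in the open unit disk.

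(3) If two infinitely renormalizable maps $f,\tilde f$ of exponent $r$ have the same types, then $R^nf-R^n\tilde f\to0$ in $C^1$.

(4) The family $1-t|x|^r$ is transverse to the contracting space at each infinitely renormalizable parameter with periods at most $p_*$.}

The Banach space in (2) is defined in \S 2.2, and (2) and (4) are made precise in \S 4.2 and \S 4.3. The proof has three steps.

(a) We construct a norm on quadratic differentials which decreases, by a controlled amount, under the push-forward by $|x|^r$ (Proposition A).

(b) A bounded orbit of the adjoint of $DR$ gives almost invariant quadratic differentials. By (a), such an orbit must vanish (Proposition B).

(c) Hence towers can be continued in $r$. We continue them to $r=30$, where uniqueness is known. Finally we count the expanding directions on the family $1-t|x|^r$.

\head{Some remarks on the scope and the sources}
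We do not settle Conjecture A for $1<r<30$, and we do not treat unbounded combinatorics. The number $30$ comes from one numerical comparison in \S 3.2; there is no reason to think it optimal.

The induced operator of \S 2.1 is that of [JMS], written for a general type. Towers are McMullen's idea [Mc]. Contraction of quadratic differentials under push-forward goes back to Thurston [DH], and Tsujii [T] used it to prove transversality. For non-even exponents, transversality at parameters with a finite critical orbit is studied in [LSS] and in the preprint [BR]; we use neither. Deducing hyperbolicity from the absence of bounded linearized orbits is a classical device; for an infinitesimal approach to renormalization see Smania [Sm]. The new ingredients are the norm of \S 3 and its application in \S 4.1.

\section*{\S 2 The Renormalization Operator and the Induced Operator}

For a diffeomorphism $\varphi$, a vector field $v$ and a linear functional $\ell$ on vector fields, put
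\[ \varphi^*v=(v\circ\varphi)/\varphi',\qquad (\varphi_*\ell)(v)=\ell(\varphi^*v). \]
Measures are regarded as such functionals, so $\varphi_*\delta_c=\delta_{\varphi(c)}/\varphi'(c)$. A number $\lambda$ also denotes the map $x\mapsto\lambda x$. We write $P(x)=|x|^r$.

\subsection*{\S 2.1 The linearization}

Let $f=F\circ P$ be renormalizable with $F$ analytic. Put $T=[f(1),1]$ and $U=F^{-1}:T\to[0,1]$. A subscript $+$ refers to $Rf$. For $1\le j\le p$ define the {\em branch} $\varphi_j:T_+\to f^j(J)$ by $\varphi_j(Rf(x))=f^j(\lambda x)$. The branches are analytic diffeomorphisms, and
\begin{equation}\label{br}
U\circ\varphi_1=|\lambda|^rU_+,\qquad P\circ\varphi_j=U\circ\varphi_{j+1}\quad(j<p),\qquad \varphi_p=\lambda .
\end{equation}
The same definitions apply to an iterate of $R$, whose branches are compositions of those of the single steps. The {\em induced operator} $\LL$ and the field $e$ are
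\[ \LL v=\sum_{j=1}^p\varphi_j^*v,\qquad e=x-rU/U'. \]
Note that $e(f(x))=f(x)-xf'(x)$ and $e(1)=1$. We write a variation of $f$ as $v\circ f$, where $v$ is a vector field on $T$ with $v(1)=0$.

\stmt{Lemma 1}{We have $DR(f)v=\LL v-(\LL v)(1)\,e_+$ and $\LL e=e_+$.}

\pf By the chain rule, the variation of $\lambda^{-1}f^p(\lambda x)$ with $\lambda$ frozen is $(\LL v)\circ Rf$. The variation of $\lambda$ is $\lambda(\LL v)(1)$, and it contributes $-(\LL v)(1)\,e_+\circ Rf$. By (\ref{br}), $\varphi_j^*x=r\varphi_{j+1}^*(U/U')$ for $j<p$. So $\LL e$ telescopes to $\varphi_p^*x-r\varphi_1^*(U/U')=e_+$. \eop

\subsection*{\S 2.2 Known bounds}

We use the following results of Sullivan's theory.

\stmt{Theorem A}{Let $r$ vary in a compact subset of $(1,\infty)$.

(a) The towers form a compact set for termwise $C^1$ convergence of the $F_n$. The numbers $|\lambda_n|$ are bounded away from $0$ and $1$. The branches of $R^N$ have derivatives at most $C\theta^N$, with $\theta<1$. There is $s_0>0$ such that each $U_n$ extends univalently to the union of $\mathbb C\setminus\mathbb R$ and the $s_0$-neighborhood of $T_n$.

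(b) If $f$ is infinitely renormalizable and $n_i\to\infty$, a subsequence of the shifted orbits $(R^{n_i+n}f)_n$ converges to a tower. If $f=1-t|x|^r$, then $R^nf$ has the extension property in (a) for all large $n$.

(c) If $r$ is an even integer, two towers with the same types coincide.}

Parts (a) and (b) are the real bounds and the convergence to the Epstein class; see [S] and [MS, Chapter VI]. These arguments do not require $r$ to be an integer; see [CS, \S4] for bounds that are locally uniform in $r$. Part (c) is the rigidity of towers [S], [Mc], [AL]. We need it only for $r=30$.

We also use three standard facts from kneading theory [MS]. Having given first $N$ types is an open condition at an infinitely renormalizable map. Every one-sided infinite sequence of types occurs in the family $1-t|x|^r$, $0<t\le2$. The parameters at which a given sequence occurs form a closed set.

Let $W_s$ be the complex $s$-neighborhood of $[0,1]$. Let $\B$ be the Banach space of bounded holomorphic functions on $W_s$ which are real on the real line, and let $\B_0=\{w\in\B:w(0)=0\}$. Renormalization is given by
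\[ F_+=\lambda^{-1}F\circ\psi_p,\qquad \psi_1(y)=|\lambda|^ry,\qquad \psi_{j+1}=(\pm F\circ\psi_j)^r, \]
where $\psi_j=U\circ\varphi_j\circ F_+$. By Theorem A we can fix $N$ so that the maps $\psi_j$ belonging to $R^N$ satisfy $|\psi_j'|\le1/5$ on $[0,1]$ along all towers. We then fix $s$ so small that they are holomorphic on $W_{2s}$, with $|\psi_j'|\le 2/9$ there.

It follows that $R^N$ is analytic in $(r,F)$ on a uniform neighborhood of the towers in $\mathbb R\times\B$, and that its values are uniformly bounded on $W_{2s}$. So its derivative is compact and depends continuously on $(r,F)$. The same holds for the induced operator, where a field $v$ has the norm $\|v\circ F\|_\B$.

From now on we keep only every $N$-th term of an orbit and write $R$ for $R^N$. The objects attached to $f_m$ are denoted by $T_m,U_m,e_m,p_m,\lambda_m,J_m,\varphi_{m,j},\LL_m$.

\subsection*{\S 2.3 Dual solutions}

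A {\em power orbit} is the forward orbit $(f_m)_{m\ge0}$ of an infinitely renormalizable map $f_0=1-t|x|^r$. By Theorem A(b) and Montel's theorem, it accumulates in $\B$ only on towers. In particular it lies in the above neighborhood from some index $m_0$ on. Constants may depend on the power orbit.

A {\em dual solution} along a tower or a power orbit is a sequence of continuous real functionals $\ell_m$ such that
\[ \ell_m=\ell_{m+1}\circ\LL_m,\qquad \ell_m(e_m)=0 . \]
By Lemma 1, these are exactly the orbits of the adjoint of $DR$ on $\B_0$. The solution is {\em bounded} if $\sup\|\ell_m\|<\infty$.

Let $v$ be holomorphic and bounded by $1$ on the $\epsilon$-neighborhood of $T_m$. Since the $\psi_j$ contract, there are $M$ and $C$, depending on $\epsilon$ but not on $m$, such that
\begin{equation}\label{imp}
\|\LL_{m+M-1}\cdots\LL_mv\|\le C .
\end{equation}
So a dual solution extends to all germs of analytic fields along $T_m$. On a power orbit this also defines $\ell_m$ for $0\le m<m_0$. Write $|\ell|_\epsilon$ for the supremum of $|\ell(v)|$ over the fields $v$ just described. Then $|\ell_m|_\epsilon\le C\|\ell_{m+M}\|$.

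The next lemma replaces a dual solution by measures.

\stmt{Lemma 2}{Let $(\ell_m)$ be a bounded dual solution. For every large $n$ there are finitely supported real measures $\mu_m$ on $[1/2,1]$, for $m\le n$, with $\mu_m(e_m)=0$ and total variation at most $C2^{m-n}\|\ell_n\|$, which have the following property. Define
\[ \nu_{n+1}=0,\qquad \nu_m=\mu_m+\nu_{m+1}\circ\LL_m . \]
Then, for each $\epsilon>0$, the numbers $|\nu_m|_\epsilon$ are bounded uniformly in $m$ and $n$, and $|\nu_m-\ell_m|_\epsilon\to0$ as $n\to\infty$ with $m$ fixed.}

\pf Identify fields with elements of $\B$. One compact set ${\cal K}\subset\B$ contains all the $e_m$ and the images of the unit ball under all the $\LL_m$. Choose $y_1>0$ with $F_m([0,y_1])\subset[1/2,1]$ for all $m$.

Every functional on $\B$ can be approximated uniformly on $\cal K$ by combinations of evaluations at points of $[0,y_1]$. This follows from the Hahn--Banach theorem in $C({\cal K})$: a measure on $\cal K$ which annihilates these evaluations has barycenter zero, by analyticity. The unit ball of $\B^*$ is totally bounded in $C({\cal K})$, so finitely many combinations suffice for a given accuracy.

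Thus, for every functional $d$ with $d(e_m)=0$, there is a finitely supported $\mu$ on $[1/2,1]$ with total variation at most $C\|d\|$ and
\[ \|(d-\mu)\circ\LL_{m-1}\|\le\|d\|/2,\qquad \mu(e_m)=0. \]
The last condition is arranged by subtracting a small multiple of $\delta_1$.

Start with $d_n=\ell_n$. Choose $\mu_m$ for $d_m$ in this way, and put $d_{m-1}=(d_m-\mu_m)\circ\LL_{m-1}$. Then $\|d_m\|\le2^{m-n}\|\ell_n\|$ and $\ell_m-\nu_m=d_m-\mu_m$. On a power orbit, stop at $m_0+1$ and let the remaining $\mu_m$ be zero. The assertions about $|\cdot|_\epsilon$ follow by iterating the recursion for $\nu_m$ a bounded number of times and using (\ref{imp}). \eop

\section*{\S 3 A Norm Contracted by the Power Map}

\subsection*{\S 3.1 The norm}

Let $D$ be a simply connected domain with hyperbolic density $\rho_D$ of curvature $-1$. A {\em weight} on $D$ is a positive function $\omega$ such that $\log(\omega/\rho_D^2)$ is $4$-Lipschitz for the hyperbolic distance. For a measurable function $Q$ on $D$ put
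\[ E_D(Q,\omega)=\frac12\iint_D\Big(\omega+\frac{|Q|^2}{\omega}\Big),\qquad \|Q\|_D=\inf_\omega E_D(Q,\omega), \]
the infimum being over all weights. If every positive function were allowed, this would be the $L^1$ norm.

These notions are invariant under conformal and anticonformal maps, when $Q$ transforms as a quadratic differential and $\omega$ as an area density. A sum of weights is a weight, and
\begin{equation}\label{cs}
\frac{|Q_1+Q_2|^2}{\omega_1+\omega_2}\le\frac{|Q_1|^2}{\omega_1}+\frac{|Q_2|^2}{\omega_2}.
\end{equation}
So $\|\cdot\|_D$ is subadditive. It is also homogeneous, and monotone in $|Q|$.

\stmt{Lemma 3}{A weight on $D$ restricts to a weight on every simply connected $D'\subset D$. Hence $\|Q\|_{D'}\le\|Q\|_D$.}

\pf Put $k=\rho_D/\rho_{D'}\le1$. Uniformize both domains at a given point. The inclusion becomes a univalent self-map $a_1z+a_2z^2+\cdots$ of the unit disk, with $|a_1|=k$. At this point the gradient of $\log k$, in the metric of $D'$, has length $|a_2/a_1|$. Pick's inequality for bounded univalent functions says that $|a_2/a_1|\le2(1-|a_1|)$. So the gradient of $\log(\omega/\rho_{D'}^2)=\log(\omega/\rho_D^2)+2\log k$ has length at most $4k+4(1-k)=4$. \eop

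Let $\Q$ be the space of finitely supported real measures $\nu=\sum\nu_c\delta_c$ on $\mathbb R$ with $\nu(1)=\nu(x)=0$. With $\mathbb H$ the upper half-plane, put
\[ Q_\nu(z)=\sum_c\frac{\nu_c}{z-c},\qquad \|\nu\|_\Q=\|Q_\nu\|_{\mathbb H}. \]
The lower half-plane gives the same value. This norm is invariant under push-forward by real affine maps.

\stmt{Lemma 4}{The functions $\omega_c(z)=|z-c|^{-1}|z+i|^{-2}$, $-1\le c\le1$, have uniformly bounded norms on $\mathbb H$. If $\nu\in\Q$ is supported in $[-1,1]$, then $\|\nu\|_\Q\le C\sum|\nu_c|$.}

\pf Let $y=\im z$. The logarithms of $y$, $y/|z-c|^2$ and $y/|z+i|^2$ are hyperbolically $1$-Lipschitz. So $\log(y^2\omega_c)$ is $2$-Lipschitz. Thus $\omega_c$ is a weight, and $\|\omega_c\|_{\mathbb H}\le\iint\omega_c\le C$. Since $\nu$ annihilates affine functions,
\[ Q_\nu(z)=\sum_c\nu_c\frac{(c+i)^2}{(z+i)^2(z-c)} , \]
which gives the second assertion. \eop

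\subsection*{\S 3.2 The contraction}

For $\nu\in\Q$ define
\[ \PP\nu=\sum_{c\ne0}\frac{\nu_c}{P'(c)}\,(\delta_{P(c)}-\delta_0). \]
This lies in $\Q$, because $P(c)/P'(c)=c/r$.

Put $h=\pi r/2$. The map $z=ie^{\zeta/r}$, $\zeta=\xi+i\eta$, sends the strip $\Sigma=\{|\eta|<h\}$ onto $\mathbb H$. Define
\begin{equation}\label{S}
\kappa_z(x)=\frac{xz^2}{z^2-x^2},\qquad
S_\nu(\zeta)=\frac{z^2}{r^2}\big(Q_\nu(z)+Q_\nu(-z)\big)=\frac2{r^2}\,\nu(\kappa_z).
\end{equation}

If $r$ is even, the half-strip $0<\eta<h$ consists of $r/2$ strips of width $\pi$. Folding them onto one of them turns $S_\nu$ into the differential of $\PP\nu$. Then (\ref{cs}) and Lemma 3 give $\|\PP\nu\|_\Q\le\|\nu\|_\Q$. For other $r$, a piece of fractional width is left over. We place it in the middle of $\Sigma$, where weights vary slowly.

Let $a\in[3\pi,4\pi)$ be the number with $h-a\in\pi\mathbb Z$, and let $\Pi=\{a-\pi<\eta<a\}$.

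\stmt{Proposition A}{There is an absolute constant $c_0>0$ with the following property. If $r\ge30$, $\nu\in\Q$, $K>0$, and $|S_\nu|\le K$ for $|\eta|\le5\pi$, then
\[ \|\PP\nu\|_\Q+\frac{c_0}{K}\iint_\Pi(\im S_\nu)^2\le\|\nu\|_\Q . \]}

\pf Write $S=S_\nu=X+iY$. This function is meromorphic in $\zeta$. It is real on the lines $\eta=0$ and $\eta=h$, and it decays exponentially as $\xi\to\pm\infty$. Its poles in $0\le\eta\le h$ are simple: each $c\neq0$ contributes the residue $c\nu_c/r$ at $r\log|c|+ih$.

In the coordinate $\zeta$, the differential $Q_\nu$ becomes $Q^0=z^2Q_\nu(z)/r^2$, and $S(\zeta)=Q^0(\zeta)+\overline{Q^0(\bar\zeta)}$. Take any weight $\omega^0$ on $\Sigma$ with $E_\Sigma(Q^0,\omega^0)<\infty$. Put $\omega(\zeta)=\omega^0(\zeta)+\omega^0(\bar\zeta)$. This is a weight on $\Sigma$, and by (\ref{cs})
\begin{equation}\label{sym}
\frac12\iint_{0<\eta<h}\Big(\omega+\frac{|S|^2}\omega\Big)\le E_\Sigma(Q^0,\omega^0).
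\end{equation}

{\it Step 1: folding.}
Write $h-a=k\pi$ and $\Sigma_j=\{a+j\pi<\eta<a+(j+1)\pi\}$ for $0\le j<k$. Let $\tau_j:\Sigma_0\to\Sigma_j$ be the vertical translation for even $j$, and the reflection in a horizontal line for odd $j$. Put $S_j=S\circ\tau_j$ for even $j$ and $S_j=\overline{S\circ\tau_j}$ for odd $j$. By Lemma 3, each $\omega_j=\omega\circ\tau_j$ is a weight on $\Sigma_0$.

The map $u=e^{\zeta-ih}$ sends $\Sigma_0$ onto the upper or the lower half-plane. So $\|\PP\nu\|_\Q=\|\tilde Q\|_{\Sigma_0}$, where
\[ \tilde Q(\zeta)=u^2Q_{\PP\nu}(u)=\sum_{c\ne0}\frac{c\nu_c}r\,\frac{u}{u-|c|^r}. \]
Put $H=\tilde Q-\sum_jS_j$. The poles of $\tilde Q$ and $S_{k-1}$ on $\partial\Sigma_0$ cancel. So $H$ is holomorphic near the closure of $\Sigma_0$, and it decays exponentially. On $\partial\Sigma_0$ the function $\tilde Q$ is real, and the imaginary parts coming from adjacent strips cancel in pairs. What remains is
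\begin{equation}\label{bd}
\im H(\xi+ia)=-Y(\xi,a),\qquad \im H(\xi+i(a+\pi))=0 .
\end{equation}

With $y=\eta-a\in(0,\pi)$, expand
\[ H=m(\xi)+\sum_{n\ge1}\big(u_n(\xi)\cos ny+iv_n(\xi)\sin ny\big), \]
where $m,u_n,v_n$ are real. The Cauchy--Riemann equations and (\ref{bd}) give
\begin{equation}\label{ode}
m'=\tfrac1\pi Y(\cdot,a),\qquad u_n'=nv_n+\tfrac2\pi Y(\cdot,a),\qquad v_n'=nu_n .
\end{equation}
The function $\int_0^aX\,d\eta$ also has derivative $Y(\cdot,a)$ and vanishes at infinity. Hence
\begin{equation}\label{mean}
m=\frac1\pi\int_0^aX\,d\eta .
\end{equation}

{\it Step 2: a weight for $H$.}
We have $\rho_\Sigma=1/(r\cos(\eta/r))$. For $|\eta|\le5\pi$ and $r\ge30$ we have $|\eta|/r\le\pi/6$. Therefore, in this range,
\[ |\partial_\xi\log\omega|\le\frac4{30\cos(\pi/6)}<b:=0.154,\qquad
|\partial_\eta\log\omega|\le\frac{4+2\sin(\pi/6)}{30\cos(\pi/6)}<\sigma:=\frac{0.605}\pi . \]
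Put $\Omega(\xi)=\frac1\pi\int_0^a\omega\,d\eta$. Then $\log\Omega$ is $b$-Lipschitz. Any positive function of $\xi$ with this property is a weight on $\Sigma_0$, since $\rho_{\Sigma_0}=1/\sin y$ and $b^2\sin^2y+4\cos^2y\le16$.

For $0\le\eta\le a$, the vertical bound gives $\omega/\Omega\le\pi\sigma/(1-e^{-3\pi\sigma})<0.723$. On $\Sigma_0$ we lose at most a further factor $e^{\pi\sigma}<1.832$. Thus
\begin{equation}\label{rat}
\omega\le0.73\,\Omega\ \hbox{ on }\Pi,\qquad \omega\le1.33\,\Omega\ \hbox{ on }\Sigma_0 .
\end{equation}

Write $H=H_1+iH_2$. On $\Sigma_0$, (\ref{cs}) gives
\[ \frac{|S+H|^2}{\omega+\Omega}\le\frac{X^2}\omega+\frac{H_1^2}\Omega+\frac{Y^2}{\omega+\Omega/2}+\frac{2H_2^2}\Omega . \]
By (\ref{mean}) and the Cauchy--Schwarz inequality, $\pi m^2/\Omega\le\int_0^aX^2/\omega\,d\eta$. By (\ref{rat}), on $\Sigma_0$,
\[ \frac1\omega-\frac1{\omega+\Omega/2}=\frac{\Omega}{\omega(2\omega+\Omega)}\ge\frac1{4.87\,\Omega}. \]
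Put $w=1/\Omega$. Combining these estimates, we obtain
\begin{equation}\label{bal}
2E_{\Sigma_0}(S+H,\omega+\Omega)\le\iint_{0<\eta<a+\pi}\Big(\omega+\frac{|S|^2}\omega\Big)+2\iint_{\Sigma_0}w|H-m|^2-\Gamma,
\end{equation}
where
\[ \Gamma=\frac1{0.73}\iint_\Pi wY^2+\frac1{4.87}\iint_{\Sigma_0}wY^2<\infty . \]

{\it Step 3: the gain exceeds the loss.}
We claim that
\begin{equation}\label{key}
2\iint_{\Sigma_0}w|H-m|^2\le\frac{69}{70}\,\Gamma .
\end{equation}
We use only that $\log w$ is $b$-Lipschitz. By truncation and monotone convergence we may assume that $w$ is bounded, which justifies the integrations by parts below. We may also assume $Y\not\equiv0$.

Let $\|\cdot\|_w$ be the norm of $L^2(w\,d\xi)$, and put $g(\eta)=\|Y(\cdot,\eta)\|_w$. By the maximum principle, $g>0$ for $0<\eta\le5\pi$.

Fix $n$, and put $\alpha=\|u_n\|_w$, $\beta=\|v_n\|_w$ and $\gamma=2g(a)/\pi$. By (\ref{ode}),
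\[ (u_nv_n)'=n(u_n^2+v_n^2)+\tfrac2\pi Y(\cdot,a)v_n . \]
Integrating against $w$ gives
\[ n(\alpha^2+\beta^2)\le b\alpha\beta+\gamma\beta\le(\alpha^2+\beta^2)^{1/2}(b^2\beta^2+\gamma^2)^{1/2}. \]
So $\alpha^2+\beta^2\le\gamma^2/(n^2-b^2)$. Summing over $n$,
\begin{equation}\label{loss}
2\iint_{\Sigma_0}w|H-m|^2\le\frac{2\pi}{3(1-b^2)}\,g(a)^2\le0.69\,\pi g(a)^2 .
\end{equation}

Since $Y$ is harmonic,
\[ \tfrac12(g^2)''=\int w(Y_\eta^2+Y_\xi^2)+\int w'YY_\xi\ge(g')^2-\tfrac14b^2g^2 . \]
Thus $g''\ge-b^2g/4$. By Sturm comparison, $g(a-y)+g(a+y)\ge2g(a)\cos(by/2)$ for $0\le y\le\pi$. Now (\ref{cs}) gives
\[ \Gamma\ge\int_0^\pi\frac{(g(a-y)+g(a+y))^2}{0.73+4.87}\,dy\ge\frac{4\pi}{5.6}\Big(1-\frac{b^2\pi^2}{12}\Big)g(a)^2\ge0.70\,\pi g(a)^2 . \]
Together with (\ref{loss}), this proves (\ref{key}).

{\it Step 4: a gain independent of the weight.}
By (\ref{ode}),
\[ (u_n\pm v_n)'=\pm n(u_n\pm v_n)+\tfrac2\pi Y(\cdot,a). \]
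These functions are bounded, so $|u_n\pm v_n|\le2K/(\pi n)$. Also $|m|\le4K$ by (\ref{mean}). Hence $\int_0^\pi|S+H|^2dy\le36\pi K^2$ for every $\xi$.

Consequently the function $t\mapsto\int_0^\pi\big(t+|S+H|^2/(\omega+t)\big)dy$ has derivative at least $3\pi/4$ for $t\ge12K$. So replacing $\Omega$ by the weight $\min(\Omega,12K)$ lowers the left side of (\ref{bal}) by at least $\frac{3\pi}4\int(\Omega-12K)_+d\xi$.

Now write $\tilde Q=(S+H)+\sum_{j\ge1}S_j$ and use the weights $\omega_j$ for the last terms. From (\ref{sym}), (\ref{bal}) and (\ref{key}),
\[ 2\|\PP\nu\|_\Q\le2E_\Sigma(Q^0,\omega^0)-\frac1{70}\iint_\Pi\frac{Y^2}\Omega-\frac{3\pi}4\int(\Omega-12K)_+\,d\xi . \]
Where $\Omega\le24K$, use the first negative term. Elsewhere use the second, together with $Y^2\le K^2$. The two terms add up to at least $(1680K)^{-1}\iint_\Pi Y^2$ in absolute value. Taking the infimum over $\omega^0$ finishes the proof. \eop

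\section*{\S 4 The Construction of the Expanding Direction}

From now on $r$ lies in an arbitrary compact interval $[30,r_1]$.

\subsection*{\S 4.1 Bounded dual solutions vanish}

\stmt{Proposition B}{(i) Every bounded dual solution along a tower is zero.

(ii) Every bounded dual solution along a power orbit with $\ell_0(1)=\ell_0(x)=0$ is zero.}

\pf Fix $k$, with $k=0$ in case (ii). Take $n$ large and the measures of Lemma 2. Define scales by $\Lambda_0=1$ and $\Lambda_{m+1}=\lambda_m\Lambda_m$. For a finitely supported measure $\mu$, let $\widehat\mu$ be the unique element of $\Q$ which differs from $\mu$ only at $0$ and $1$. Write $\nu=\nu_k$ and $U=U_k$.

{\it Step 1: $\widehat\nu$ loses little norm.}
Let $\varphi_1,\dots,\varphi_q$ be the branches of the renormalization leading from $f_k$ to $f_m$. (If $m=k$, the only branch is the identity.) The contribution of $\mu_m$ to $\nu$ is $\sum_j\varphi_{j*}\mu_m$. By (\ref{br}), its image under $P_*-U_*$ telescopes, and we get
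\[ P_*\nu-U_*\nu=\sum_{m=k}^n\big(|\Lambda_m/\Lambda_k|^r\big)_*\big(P_*\mu_m-U_{m*}\mu_m\big). \]
The measure $P_*\mu_m-U_{m*}\mu_m$ has first moment $\mu_m(e_m)/r=0$. Adding an atom at $0$ therefore makes it an element $\chi_m$ of $\Q$. By Lemmas 2 and 4, $\|\chi_m\|_\Q\le C2^{m-n}\|\ell_n\|$. An element of $\Q$ supported in $\{0,1\}$ is zero, so
\[ \PP\widehat\nu=\widehat{U_*\nu}+\sum_m\big(|\Lambda_m/\Lambda_k|^r\big)_*\chi_m . \]
By scale invariance,
\begin{equation}\label{bot}
\|\PP\widehat\nu\|_\Q\ge\|\widehat{U_*\nu}\|_\Q-C\|\ell_n\| .
\end{equation}

In case (i), fix $\epsilon<s_0/3$. The kernel
\[ \frac1{z-x}-\frac{U'(z)^2}{U'(x)(U(z)-U(x))} \]
is holomorphic and uniformly bounded for $z,x$ within $2\epsilon$ of $T_k$. The atoms added in forming $\widehat\nu$ and $\widehat{U_*\nu}$ are $O(|\nu|_\epsilon)$. Farther than $2\epsilon$ from $T_k$ we have $|Q_{\widehat\nu}(z)|\le C|\nu|_\epsilon(1+|z|)^{-3}$. Hence, on all of $\mathbb H$,
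\[ |Q_{\widehat\nu}|\le\big|(Q_{\widehat{U_*\nu}}\circ U)\,U'^2\big|+C|\nu|_\epsilon\,(\omega_0+\omega_1+\omega_{f_k(1)}), \]
with $\omega_c$ as in Lemma 4. The map $U$ sends $\mathbb H$ univalently into the lower half-plane. So Lemmas 3 and 4 give $\|\widehat\nu\|_\Q\le\|\widehat{U_*\nu}\|_\Q+C|\nu|_\epsilon$. With (\ref{bot}),
\begin{equation}\label{def}
\|\widehat\nu\|_\Q-\|\PP\widehat\nu\|_\Q\le C\big(\|\ell_n\|+|\nu_k|_\epsilon\big).
\end{equation}

In case (ii), $U$ is affine. Then $\widehat{U_*\nu}-U_*\widehat\nu$ has total variation $O(|\nu(1)|+|\nu(x)|)$. So (\ref{def}) holds with $|\nu_0(1)|+|\nu_0(x)|$ in place of $|\nu_k|_\epsilon$. This quantity tends to $0$ as $n\to\infty$.

{\it Step 2: passing to the limit.}
Rescaling $\widehat\nu$ does not change the left side of (\ref{def}). Let $S$ be the function (\ref{S}) of $\Lambda_{k*}\widehat\nu$. We have
\[ \nu_m=\beta_m+\lambda_{m*}\nu_{m+1},\qquad \beta_m=\mu_m+\sum_{j<p_m}(\varphi_{m,j})_*\nu_{m+1}, \]
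and $\lambda^*\kappa_z=\kappa_{z/\lambda}$. So for every $l$ with $k\le l\le n+1$,
\[ \frac{r^2}2S=\sum_{k\le m<l}\beta_m(\kappa_{z/\Lambda_m})+\nu_l(\kappa_{z/\Lambda_l})-\nu_k(x)\,\kappa_{z/\Lambda_k}(1). \]

For $|\eta|\le5\pi$, the point $z$ lies within the angle $\pi/6$ of the imaginary axis. The images of the branches with $j<p_m$ stay a definite distance from $0$. So for such $z$, Lemma 2 gives
\[ |\beta_m(\kappa_z)|\le C|z|^2,\qquad\hbox{and}\qquad |\nu_m(\kappa_z)|\le C\quad\hbox{if }|z|\ge1 . \]
Choose the least $l\in[k,n]$ with $|\Lambda_l|\le|z|$, or $l=n+1$ if there is none. The scales decrease geometrically, so $|S|\le K$ for $|\eta|\le5\pi$, with $K$ independent of $k$ and $n$.

Let $n\to\infty$ and then, in case (i), $k\to-\infty$. The function $S$ converges to $S_\ell$, where for every $l$
\begin{equation}\label{Sl}
\frac{r^2}2S_\ell=\sum_{m<l}\ \sum_{j<p_m}\ell_{m+1}\big(\varphi_{m,j}^*\kappa_{z/\Lambda_m}\big)+\ell_l(\kappa_{z/\Lambda_l}).
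\end{equation}
Proposition A, (\ref{def}) and Fatou's lemma give
\begin{equation}\label{L2}
\iint_\Pi(\im S_\ell)^2\le C\Big(\limsup_{n\to\infty}\|\ell_n\|+\limsup_{k\to-\infty}|\ell_k|_\epsilon\Big)<\infty .
\end{equation}
In case (ii) the second term on the right is absent.

{\it Step 3: if $\im S_\ell=0$ on $\Pi$, then $\ell=0$.}
In this case $S_\ell$ is constant. Regard the terms of (\ref{Sl}) as functions of $u=z^2$. The term $(m,j)$ is holomorphic on the sphere outside the interval $I_{m,j}=\{(\Lambda_mx)^2:x\in f_m^j(J_m)\}$. The last term is holomorphic outside $[0,\Lambda_l^2]$.

All these intervals are disjoint. Indeed, $f_m$ is even and $f_m(J_m),\dots,f_m^{p_m}(J_m)$ are disjoint, so the images of $J_m,\dots,f_m^{p_m-1}(J_m)$ under $x\mapsto x^2$ are disjoint.

Therefore the term $(l-1,1)$ extends holomorphically across $I_{l-1,1}$. It vanishes at $u=0$, so it vanishes identically. Thus $(\varphi_{l-1,1})_*\ell_l$ annihilates all the fields $x/(u-x^2)$ which are regular on $f_{l-1}(J_{l-1})$. This interval lies in $(0,1]$, so $x^2$ is a coordinate near it. By Cauchy's formula the functional annihilates every germ. Hence $\ell_l=0$. Since $l$ can be arbitrarily large, $\ell=0$.

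{\it Step 4: conclusion.}
We show that $\|\ell_m\|\to0$ as $|m|\to\infty$. Otherwise, shift the orbit and the solution by indices $m_i$ with $|m_i|\to\infty$ and $\inf\|\ell_{m_i}\|>0$. A subsequence of the orbits converges to a tower. The operators $\LL_m$ converge in norm and are compact. So a further subsequence of the solutions converges termwise in norm to a nonzero bounded dual solution $\ell'$ along this tower.

By (\ref{imp}) and (\ref{Sl}), $S_{\ell'}$ is the limit of the translates $S_\ell(\zeta+r\log|\Lambda_{m_i}|)$. Since the integral in (\ref{L2}) is finite, $\im S_{\ell'}=0$ on $\Pi$. This contradicts Step 3.

So the right side of (\ref{L2}) is zero, and Step 3 gives $\ell=0$. \eop

\subsection*{\S 4.2 Uniqueness and hyperbolicity}

Write $A_m=DR(f_m):\B_0\to\B_0$.

\stmt{Lemma 5}{There is $C$ such that along every tower with $r\in[30,r_1]$, and for every bounded sequence $(h_m)$ in $\B_0$, the equations $u_{m+1}-A_mu_m=h_m$ have a solution with $\sup\|u_m\|\le C\sup\|h_m\|$.}

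\pf For a bounded sequence $\ell$ in $\B_0^*$ put $(\Delta\ell)_m=\ell_m-\ell_{m+1}\circ A_m$. We claim that
\[ \sup\|\ell_m\|\le C_1\sup\|(\Delta\ell)_m\| \]
with a uniform $C_1$. If not, after shifting there are towers and sequences with $\sup\|\ell_m\|=1$, $\|\ell_0\|\ge1/2$ and $\Delta\ell\to0$. As in Step 4 above, a subsequence converges to a nonzero bounded dual solution. This contradicts Proposition B.

Apply the claim to $\theta^{|m-k|}\ell_m$, where $\theta<1$ satisfies $C_1(\theta^{-1}-1)\sup\|A_m\|\le1/2$. This gives
\[ \|\ell_k\|\le2C_1\sum_m\theta^{|m-k|}\|(\Delta\ell)_m\| . \]
Summing over $k$ shows that $\Delta$ is uniformly bounded below on summable sequences.

On these sequences, $\Delta$ is the adjoint of $(u_m)\mapsto(u_m-A_{m-1}u_{m-1})$ acting on sequences which tend to zero. By the closed range theorem, the lemma holds when $h$ has finite support. For general $h$, truncate and pass to a termwise limit, using the compactness of the $A_m$. \eop

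We say that $(A_m)$ is {\em hyperbolic} if there are invariant splittings $\B_0=E^u_m\oplus E^s_m$ with uniformly bounded projections such that:
\begin{itemize}
\item $A_m:E^u_m\to E^u_{m+1}$ is invertible;
\item forward products of length $n$ on $E^s$, and backward products on $E^u$, have norm at most $C\theta^n$, with $\theta<1$.
\end{itemize}
A bounded sequence $(A_m)$ is hyperbolic if and only if the equations of Lemma 5 have a unique bounded solution for every bounded $h$. The constants depend only on $\sup\|A_m\|$ and on the bound for the solution. Hyperbolicity and $\dim E^u$ persist under uniformly small perturbations. For these facts see [H, \S7.6].

\stmt{Proposition C}{For every $r\in[30,r_1]$, each two-sided sequence of types belongs to exactly one tower. Along the towers, $(A_m)$ is uniformly hyperbolic.}

\pf For existence, take a power orbit whose sequence of types contains every finite word, and apply Theorem A(b).

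On the space of bounded sequences $(F_m)$ in $1+\B_0$, consider
\[ \Phi_r\big((F_m)\big)=\big(F_{m+1}-R_r(F_m)\big)_m . \]
This map is defined on a uniform neighborhood of the towers. It is $C^1$ there, with a uniformly continuous derivative, also in $r$. Its zeros near a given tower are towers with the same types. By Lemma 5, its derivative at a tower is onto. The Lyusternik--Graves theorem [DR] therefore gives
\begin{equation}\label{LG}
\operatorname{dist}\big({\bf F},\Phi_{r'}^{-1}(0)\big)\le C\|\Phi_{r'}({\bf F})\|
\end{equation}
for all $(r',{\bf F})$ near that tower and its exponent.

Let $\cal G$ be the set of $r\in[30,r_1]$ for which towers are determined by their types. It contains $30$ by Theorem A(c). It is closed, since by (\ref{LG}) two distinct towers with the same types persist for nearby exponents.

Let $r\in\cal G$. If $u\ne0$ were in the kernel of $D\Phi_r$ at a tower $\bf F$, then (\ref{LG}) would give towers ${\bf F}+tu+o(t)$ with the same types. So $D\Phi_r$ is invertible, and its inverse is bounded uniformly by Lemma 5. This proves uniform hyperbolicity for $r\in\cal G$. It also gives $\epsilon>0$ such that, for $|r'-r|<\epsilon$, the map $\Phi_{r'}$ is injective on the $\epsilon$-ball about each tower of exponent $r$.

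Suppose that $r_i\to r$ with $r_i\notin\cal G$. Then some tower of exponent $r_i$ is at distance at least $\epsilon$ from the tower of exponent $r$ with the same types. Shift both so that their terms of index $0$ are at least $\epsilon/2$ apart, and pass to a limit. We obtain two distinct towers of exponent $r$ with the same types, a contradiction. So $\cal G$ is also open, and ${\cal G}=[30,r_1]$. \eop

This proves part (1) of the Main Theorem. Part (3) follows. Indeed, limits of the shifted orbits of $f$ and $\tilde f$ along a common subsequence are towers with the same types, so they coincide.

\subsection*{\S 4.3 Counting the expanding directions}

\stmt{Proposition D}{Along every tower, $\dim E^u_m=1$. Along every power orbit, the vectors $\partial_tR^m(1-t|x|^r)$ grow exponentially in $\B_0$.}

\pf Fix a tower and put $d=\dim E^u_m$. This is finite, since the $A_m$ are compact. Take any power orbit with the same types for $m\ge0$. By uniqueness, it is asymptotic to the tower in $\B$. So from some index on, its derivatives are hyperbolic with the same $d$.

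The functionals which vanish on its contracting spaces give a $d$-dimensional space $Z$ of dual solutions. These decay exponentially as $m\to\infty$.

For $f_0=1-t|x|^r$, the variation $\partial_tf_0$ corresponds to the field $v_0=(x-1)/t$, and $e_0=x-r(x-1)$. These two fields span the affine fields. So if $\ell\in Z$ and $\ell_0(v_0)=0$, then $\ell_0(1)=\ell_0(x)=0$, and $\ell=0$ by Proposition B(ii). Thus $\ell\mapsto\ell_0(v_0)$ is injective on $Z$, and $d\le1$.

Suppose that $d=0$. Then every power orbit with these types attracts all nearby orbits. So the set of $t\in(0,2]$ with these types is open. It is also closed and nonempty, and it omits small $t$. This is impossible. Hence $d=1$.

Finally, let $0\ne\ell\in Z$ and $v_m=A_{m-1}\cdots A_0v_0$. Then $\ell_m(v_m)=\ell_0(v_0)\neq0$, while $\|\ell_m\|$ decays exponentially. So $v_m$ is not in the contracting space, and $\|v_m\|$ grows exponentially. Every power orbit arises in this way, since its types extend to a two-sided sequence. \eop

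This proves part (4) and the first assertions of part (2).

It remains to treat periodic points, for which we return to the original meaning of $R$. If the types have period $k$, uniqueness makes the tower periodic. This gives a unique $g$ with these types and $R^kg=g$. Consider $DR^k(g)$ on germs of analytic variations of $F$ along $[0,1]$. By (\ref{imp}), every generalized eigenvector with a nonzero eigenvalue lies in the complexification of $\B_0$. On that space $(DR^k(g))^N$ is compact and hyperbolic, with a one-dimensional expanding space. So, counted with multiplicity, $DR^k(g)$ has exactly one eigenvalue outside the open unit disk. This eigenvalue is real and has modulus greater than one. The Main Theorem is proved.

\end{document}
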